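\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\Dky}{D_{\mathrm{KY}}}
\newcommand{\tX}{\widetilde X}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tx}{\tilde x}
\newcommand{\bY}{\mathbf Y}
\newcommand{\btY}{\widetilde{\mathbf Y}}
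\newcommand{\bw}{\mathbf w}

\title[The Kaplan--Yorke formula for stochastic delay equations]{The Kaplan--Yorke Formula for the Mackey--Glass Equation with Multiplicative Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{stochastic delay differential equation; Mackey--Glass equation; Kaplan--Yorke conjecture; sample measure; Lyapunov exponent; local entropy}
\subjclass[2020]{34K50, 37L55, 37L30, 37H15}

\begin{document}
\begin{abstract}
We prove the Kaplan--Yorke formula for
\begin{equation*}
 dX(t)=[-\gamma X(t)+r f(X(t-\tau))]\,dt+\sigma X(t)\,dW(t),
\end{equation*}
where $f$ belongs to a class of analytic feedbacks containing those of Mackey--Glass and Nicholson. Whenever a positive stationary solution exists and its first Lyapunov exponent is not zero, the law of its history given the noise is exact dimensional, and its dimension is the Kaplan--Yorke dimension of the Lyapunov spectrum. This holds for every delay and every $\sigma>0$, with no genericity or hyperbolicity assumption, although the phase space is infinite dimensional and there is only one Brownian motion. We also obtain Pesin's formula for a local entropy. The proof estimates the probability that two solutions with the same noise come close, by varying the noise shortly before they were last apart.
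\end{abstract}
\maketitle

\section{Introduction}
\noindent The equation
\begin{equation}\label{eq:det}
 x'(t)=-\gamma x(t)+rf(x(t-\tau)),\qquad f(x)=\frac{x}{1+x^n},
\end{equation}
was proposed by Mackey and Glass \cite{MG} as a model of blood production and has become a standard example of infinite dimensional chaos. The choice $f(x)=x\e^{-x}$ gives Nicholson's blowflies equation. In 1982 Farmer \cite{Farmer} computed Lyapunov spectra of \eqref{eq:det} and used the equation to test a conjecture of Kaplan and Yorke \cite{KY,FKYY}. The conjecture says that the natural measure of a typical system with Lyapunov exponents $\lambda_1\ge\lambda_2\ge\cdots$ has dimension
\begin{equation}\label{eq:KY}
 \Dky:=J+\frac{\Sigma_J}{|\lambda_{J+1}|},\qquad
 \Sigma_k:=\lambda_1+\dots+\lambda_k,\qquad J:=\max\{k\ge0:\Sigma_k\ge0\}.
\end{equation}
Dimensions of attractors of delay equations have routinely been computed from \eqref{eq:KY} ever since.

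Upper bounds of the form \eqref{eq:KY} are known in great generality, also for infinite dimensional and for random systems \cite{CF,Debussche,DO,Ledrappier,Thieullen}. The content of the conjecture is the lower bound, which fails for some systems. Equality holds for SRB measures of surface diffeomorphisms \cite{Young}. Ledrappier and Young \cite{LYdim} proved it for compositions of independent random diffeomorphisms of a compact manifold, when the randomness is rich enough to diffuse tangent subspaces or pairs of points. To our knowledge, it has not been proved for any of the classical delay or partial differential equations, with or without noise. For \eqref{eq:det}, even the existence of chaotic orbits was established only recently, by a computer-assisted proof \cite{HLM}.

Van den Bosch, van Gaans, and Verduyn Lunel \cite{BGV} approach the dynamics of \eqref{eq:det} through the invariant measures of the It\^o equation
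\begin{equation}\label{eq:main}
 dX(t)=[-\gamma X(t)+r f(X(t-\tau))]\,dt+\sigma X(t)\,dW(t).
\end{equation}
Van den Bosch and Stavroulakis \cite{BS} settled their persistence conjecture and so obtained a non-trivial invariant measure for the Mackey--Glass and Nicholson feedbacks. We show here that this measure, conditioned on the noise, obeys the Kaplan--Yorke formula. The constants $\gamma,r,\tau,\sigma$ are positive and otherwise arbitrary, and we make two assumptions.
\begin{itemize}
\item[(A)] $f:(0,\infty)\to[0,\infty)$ is real analytic and not constant, and $f,f',f''$ are bounded.
\item[(B)] The segment process of \eqref{eq:main} has an invariant probability measure $\nu$ on $C([-\tau,0];(0,\infty))$.
\end{itemize}

\medskip
\noindent\textbf{Definitions.} The measure $\nu$ is unique (Proposition~\ref{prop:doob}). Let $X$ be the corresponding stationary solution on $\R$. The \emph{sample measure} $\mu_W$ is the conditional law of $X|_{[-\tau,0]}$ given $W$. It describes an ensemble of populations that were distributed according to $\nu$ in the remote past and have shared one environment since. The \emph{Lyapunov exponents} $\lambda_1\ge\lambda_2\ge\cdots$ are those of the linearization of \eqref{eq:main} along $X$, repeated according to multiplicity. They tend to $-\infty$, and we read $\Dky=J$ if $\lambda_{J+1}=-\infty$. Balls $B(x,\delta)$ refer to the supremum norm.

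\begin{theorem}[Kaplan--Yorke formula]\label{thm:KY}
Assume \textnormal{(A)}, \textnormal{(B)}, and $\lambda_1\ne0$. Then, for almost every $W$,
\begin{equation}\label{eq:exact}
 \lim_{\delta\to0^+}\frac{\log\mu_W(B(x,\delta))}{\log\delta}=\Dky
 \qquad\text{for $\mu_W$-almost every }x.
\end{equation}
In particular, $\mu_W$ has Hausdorff dimension $\Dky$.
\end{theorem}

The same argument gives the rate at which solutions with a common noise separate. Let $\tX$ be a copy of $X$ that is driven by $W$ and is conditionally independent of $X$ given $W$. For $\delta>0$, let $\underline h(\delta)$ and $\overline h(\delta)$ be the lower and upper limits, as $t\to\infty$, of
\[
 -\frac1t\log\PP\bigl\{|\tX(s)-X(s)|<\e^{-\delta t}\text{ for all }s\in[-t,0]\bigm| X\bigr\}.
\]

\begin{theorem}[Pesin's formula for the local entropy]\label{thm:pesin}
Assume \textnormal{(A)} and \textnormal{(B)}. Then, almost surely,
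\[
 \lim_{\delta\to0^+}\underline h(\delta)=\lim_{\delta\to0^+}\overline h(\delta)=\sum_i\max\{\lambda_i,0\}.
\]
\end{theorem}

Assumption (B) is what the persistence theory provides. From \cite[Cor.~1.6 and Prop.~5.2]{BS} we obtain the following.

\begin{corollary}
Let $f(x)=x/(1+x^n)$ with real $n\ge1$, or $f(x)=x\e^{-x}$. Suppose $r>\gamma+\sigma^2/2$ or, more generally, that the linearization of \eqref{eq:main} at zero has a positive first Lyapunov exponent. Then the conclusion of Theorem~\ref{thm:pesin} holds, and so does \eqref{eq:exact} unless $\lambda_1=0$.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:KY} contains a dichotomy. If $\lambda_1<0$, the sample measures have dimension zero. If $\lambda_1>0$, they have no atoms, and every set of positive $\mu_W$-measure has Hausdorff dimension at least $\Dky\ge1$. Multiple exponents, and zero exponents other than $\lambda_1$, are allowed. We do not determine the sign of $\lambda_1$; see Section~\ref{sec:interp}.
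\end{remark}

\begin{remark}
The quantity in Theorem~\ref{thm:pesin} is the analogue, conditional on the noise, of the neutralized local entropy of Ben Ovadia and Rodriguez Hertz \cite{BRH}. Pesin's formula for random diffeomorphisms is due to Ledrappier and Young \cite{LYent}. For its relation to SRB measures in Banach spaces, see \cite{BY}.
\end{remark}

The proof in \cite{LYdim} rests on the theory of partial dimensions along stable foliations. We use a direct estimate instead. Suppose two solutions are within $\e^{-u}$ of each other at time $0$, and let $-n$ be the last time at which they were far apart. Shortly before that time, we vary the noise so that the future of the first solution is unchanged while the second moves in $k$ independent directions. The dynamics multiplies $k$-dimensional volume by about $\e^{n\Sigma_k}$, so the encounter has probability at most about $\e^{-ku-n\Sigma_k}$. We may choose $k$ and must sum over $n$, and for $\lambda_1>0$
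\[
 \min_{n\in[0,\infty)}\max_{k:\,\lambda_k>-\infty}\,(ku+n\Sigma_k)=\Dky\,u .
\]
The difficulty is that a compact solution operator can contract a difference arbitrarily fast, and that the variation may be degenerate. We show that there are many times at which the normalized difference lies in a fixed compact set. A purely qualitative nondegeneracy statement then suffices, because it is very unlikely to fail at all of them.

Several ingredients are borrowed. Lower bounds on dimension from pairs of points and transversality go back to Falconer \cite{Falconer}; see also \cite{JPS}. That noise can supply the transversality is the idea of \cite{LYdim}. Our nondegeneracy proof uses quadratic variations in the manner of Mattingly and Pardoux \cite{MP}, and the upper bound on the dimension adapts the covering arguments of \cite{DO,Ledrappier,Thieullen}.

Section~\ref{sec:solutions} sets up the random dynamical system. Section~\ref{sec:prelim} constructs the variation of the noise and bounds the probability of an encounter. Section~\ref{sec:proofs} proves the two theorems, and Section~\ref{sec:interp} discusses their scope.

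\section{Properties and representation of solutions}\label{sec:solutions}
\noindent We assume (A) and (B) throughout and rescale time so that $\tau=1$. Put $\cC=C([-1,0];\R)$, let $\cC_+$ be the open convex set of strictly positive elements, and set $c=\gamma+\sigma^2/2$. As in \cite[Prop.~2.2]{BS}, the solution with a history in $\cC_+$ satisfies
\begin{equation}\label{eq:voc}
 X(t)=\Phi(t)\Bigl[X(0)+r\int_0^t\Phi(s)^{-1}f(X(s-1))\,ds\Bigr],\qquad \Phi(t)=\e^{\sigma W(t)-ct}.
\end{equation}
We use \eqref{eq:voc} to define the solution for every continuous path $W$ with $W(0)=0$. For $Y=\log X$ it reads
\begin{equation}\label{eq:log}
 Y(t)=Y(0)+\int_0^tH(\bY(s))\,ds+\sigma W(t),\qquad H(b_1,b_2)=-c+r\e^{-b_1}g(b_2),
\end{equation}
where $g(b)=f(\e^b)$. Bold letters denote pairs, as in $\bY(s)=(Y(s),Y(s-1))$, and $H_1,H_2$ are the partial derivatives of $H$. By \eqref{eq:log}, the path $X$ determines $W$.

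For integers $j$, let $x_j=X(j+\cdot)\in\cC_+$. Then $x_{j+1}=\varphi_j(x_j)$, where the map $\varphi_j$ depends only on the increments of $W$ on $[j,j+1]$. Write $\varphi_{i,j}=\varphi_{j-1}\circ\dots\circ\varphi_i$ and
\[
 \Lambda_j=C_0\exp\Bigl(2\sigma\max_{0\le t\le1}|W(j+t)-W(j)|\Bigr),\qquad L=\EE\log\Lambda_0,
\]
with a large constant $C_0\ge1$. The $\Lambda_j$ are i.i.d.\ and have moments of all orders.

\begin{lemma}\label{lem:map}
\textnormal{(i)} $\varphi_j(x)$ is a smooth function of $x$ and of the noise, and its first two derivatives are bounded on bounded sets. The operator $D\varphi_j(x)$ is compact, and
\[
 \|D\varphi_j(x)\|\le\Lambda_j,\qquad\|D^2\varphi_j(x)\|\le\Lambda_j,\qquad 1+\|\varphi_j(x)\|\le\Lambda_j(1+\|x\|).
\]
\textnormal{(ii)} For $\kappa>0$, the image under $\varphi_j$ of a set of diameter at most $\delta$ is covered by at most $\exp(C\e^\kappa\Lambda_j^2)$ sets of diameter at most $\delta\e^{-\kappa}$, where $C$ is an absolute constant.
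\end{lemma}

\begin{proof}
Part (i) follows by differentiating \eqref{eq:voc} and using the Arzel\`a--Ascoli theorem. Moreover, $\varphi_0(x)-\varphi_0(x')$ is the product of $\Phi\le\Lambda_0$ and a function whose norm and Lipschitz constant are at most $\Lambda_0\|x-x'\|$. The functions with norm and Lipschitz constant at most one can be covered by $\e^{C/\eta}$ sets of diameter $\eta\le1$. This gives (ii).
\end{proof}

The next argument is classical; compare \cite{Scheutzow}.

\begin{proposition}\label{prop:doob}
For each history in $\cC_+$, the law of $Y$ on a bounded interval $[0,t]$ is equivalent to that of $Y(0)+\sigma W$. The measure $\nu$ is unique, $x(0)$ has a density under $\nu$, and the stationary sequence $(x_j)$ is mixing.
\end{proposition}

\begin{proof}
The drift in \eqref{eq:log} is bounded on bounded sets. By Girsanov's theorem the two laws are therefore equivalent on each set $\{\sup_{[0,t]}|Y|<m\}$, and these sets exhaust the path space. Hence, for every history, the law of $(Y(1),Y(1+\cdot)-Y(1))$ in $\R\times C([0,1])$ is equivalent to the product of Lebesgue measure and the law of $\sigma W$. All two-step transition probabilities are thus equivalent. By Doob's theorem \cite{KS}, the transition probabilities converge to $\nu$ in total variation, and the claims follow.
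\end{proof}

From now on $\PP$ is the law of the stationary solution on $C(\R;(0,\infty))$, and $T$ is the unit shift. All nonzero powers of $T$ are ergodic. Let $\mathcal W_N$ be the $\sigma$-field generated by the increments of $W$ after time $-N$. The law of $x_0$ given $\mathcal W_N$ is $(\varphi_{-N,0})_*\nu$, which tends to $\mu_W$ by martingale convergence.

Put $A_j=D\varphi_j(x_j)$ and $A_{i,j}=A_{j-1}\cdots A_i$. The zeros of $f'$ are countable, and by Proposition~\ref{prop:doob} a solution spends no time in a countable set. Thus $A_j$ is almost surely injective. A stationary sequence $R_j\ge1$ is \emph{tempered} if $\log R_j=o(|j|)$ almost surely. This is the case whenever $\log R_1-\log R_0$ is bounded above or below by an integrable function \cite{Mane}. Call $k\ge1$ a \emph{gap index} if $\lambda_k>\lambda_{k+1}$.

We use the multiplicative ergodic theorem for compact injective cocycles on a separable Banach space \cite{LianLu,Blumenthal} in the following form. Each finite exponent has an invariant measurable Oseledets space, whose dimension is its multiplicity, and on which the cocycle grows at that rate in both time directions. For a gap index $k$, let $E_j$ be the $k$-dimensional sum of the spaces for $\lambda_1,\dots,\lambda_k$. It has a closed complement $F_j$ with $A_jF_j\subset F_{j+1}$, and the projections $\Pi_j$ onto $E_j$ along $F_j$ have tempered norms. Almost surely, as $m\to\infty$,
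\begin{gather*}
 \frac1m\log\|A_{0,m}\|\to\lambda_1,\qquad
 \frac1m\log\|A_{0,m}|_{F_0}\|\to\lambda_{k+1},\\
 \frac1m\log\det(A_{-m,0}|_{E_{-m}})\to\Sigma_k .
\end{gather*}
Determinants are always taken in absolute value, with volume on $E_j$ normalized so that the unit ball has volume one.

Fix $\lambda_{k+1}<\lambda^-<\lambda^+<\lambda_k$ and define the usual adapted norms
\begin{align*}
 |v|_j&=\sup_{m\ge0}\e^{m\lambda^+}\|(A_{j-m,j}|_{E_{j-m}})^{-1}v\|,&&v\in E_j,\\
 |v|_j&=\sup_{m\ge0}\e^{-m\lambda^-}\|A_{j,j+m}v\|,&&v\in F_j.
\end{align*}
They dominate $\|\cdot\|$ and satisfy
\begin{equation}\label{eq:adapted}
 |A_jv|_{j+1}\ge\e^{\lambda^+}|v|_j\quad(v\in E_j),\qquad |A_jv|_{j+1}\le\e^{\lambda^-}|v|_j\quad(v\in F_j).
\end{equation}
On either space, $C_j=\sup_v|v|_j/\|v\|$ is finite and $C_j\le\text{const}\cdot\Lambda_jC_{j+1}$, so $C_j$ is tempered. By Lemma~\ref{lem:map}, so is $1+\|x_j\|$. Given finitely many gap indices, there is therefore one tempered sequence $R_j\ge1+\|x_j\|$ such that, for each of them,
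\begin{equation}\label{eq:R}
 |\Pi_jv|_j\le R_j\|v\|,\qquad|(I-\Pi_j)v|_j\le R_j\|v\|,\qquad v\in\cC.
\end{equation}

Finally, we introduce a second solution. Under $\PP_N$, let $X$ and $\tX$ both have law $\PP$, be independent up to time $-N$, and be driven by the same noise increments afterwards. They are conditionally independent given $\mathcal W_N$. Under $\PP_\infty$, let them share $W$ and be conditionally independent given $W$. By martingale convergence, for measurable sets $U,V$ of paths,
\begin{equation}\label{eq:rect}
 \PP_N(U\times V)=\EE\bigl[\PP(U\mid\mathcal W_N)\,\PP(V\mid\mathcal W_N)\bigr]\longrightarrow\PP_\infty(U\times V).
\end{equation}
Objects attached to $\tX$ carry a tilde, and
\[
 d_j=\|\tx_j-x_j\|,\qquad\rho_j=\|\log\tx_j-\log x_j\|.
\]

\section{Preliminary lemmata}\label{sec:prelim}
\noindent Section~\ref{sec:vary} shows that the noise can move one solution in a dense set of directions while fixing the future of another. Section~\ref{sec:times} makes this quantitative at suitable times. Section~\ref{sec:cones} follows volumes along the orbit, and Section~\ref{sec:encounter} combines these facts.

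\subsection{Varying the noise}\label{sec:vary}
A \emph{pair state} is a triple $z=(x,\rho,w)\in\cC_+\times[0,\infty)\times\cC$ with $\|w\|=1$. In this subsection $Y=\log X$ and $\tY=\log\tX$ solve \eqref{eq:log} on $[0,4]$ with the same $W$ and with histories $\log x$ and $\log x+\rho w$. Extend $w$ to $[-1,4]$ by the linear equation
\[
 w'(t)=\int_0^1\nabla H\bigl((1-\theta)\bY(t)+\theta\btY(t)\bigr)\,d\theta\cdot\bw(t).
\]
Then $\tY=Y+\rho w$, and for $\rho=0$ the function $w$ is a tangent vector. For a smooth function $K$ on $\R^2$, put
\[
 K^{[\rho]}(b,v)=\frac{K(b+\rho v)-K(b)}\rho\quad(\rho>0),\qquad K^{[0]}(b,v)=\nabla K(b)\cdot v.
\]

Let $h_1,h_2,\dots$ be the Faber--Schauder tent functions on $[1,2]$, extended by zero. We normalize them so that $\sum\xi_ih_i$, with independent standard normal $\xi_i$, is $\sigma$ times a Brownian bridge. Replace $Y$ by $Y+\sum\xi_ih_i$, with a finite sum, define a new noise by \eqref{eq:log}, and recompute $\tY$ with this noise. Neither $Y$ after time $2$ nor the noise increments after time $3$ are affected. Since $(\tY-Y)'=H(\btY)-H(\bY)$, the derivative of $\tY-Y$ with respect to $\xi_i$ at $\xi=0$ is $\rho\zeta_i$, where $\zeta_i$ has zero history and solves
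\begin{equation}\label{eq:zeta}
 \zeta'(t)=H_1(\btY(t))\zeta(t)+H_2(\btY(t))\zeta(t-1)+e(t)
\end{equation}
with the forcing
\[
 e(t)=H_1^{[\rho]}(\bY(t),\bw(t))\,h_i(t)+H_2^{[\rho]}(\bY(t),\bw(t))\,h_i(t-1).
\]
Consequently,
\begin{equation}\label{eq:G}
 \frac{\partial\tx_4}{\partial\xi_i}=\rho\,G_i,\qquad G_i:=(\tX\zeta_i)(4+\cdot)\in\cC.
\end{equation}
Both $w$ and $G_i$ depend continuously on $(z,W)$, also at $\rho=0$.

\begin{lemma}\label{lem:rough}
Let $B(t)=(Y(t+1),Y(t),Y(t-1))$ for $t\in[1,2]$. Almost surely, the following holds for all Lipschitz functions $\alpha:[1,2]\to\R^m$ and all smooth $\Psi:\R^3\times\R^m\to\R$ that are real analytic in the first argument. If $\Psi(B(t),\alpha(t))=0$ for all $t$, then $\Psi(b,\alpha(t))=0$ for all $t$ and all $b\in\R^3$.
\end{lemma}

\begin{proof}
Since $Y-\sigma W$ is $C^1$ on $[0,3]$, the matrix of quadratic covariations of $B$ along the dyadic partitions is almost surely $\sigma^2I\,dt$. Fix such a path. By Taylor's formula, the quadratic variation of $\Psi(B,\alpha)$ is $\sigma^2\int_1^2|\nabla_b\Psi(B,\alpha)|^2dt$. Hence $\nabla_b\Psi(B,\alpha)\equiv0$. Repeating the argument shows that all $b$-derivatives vanish along the path, and analyticity gives the claim.
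\end{proof}

\begin{lemma}[Density of the variations]\label{lem:dense}
Fix a pair state $z$. Almost surely, either $w\equiv0$ on $[0,1]$ or the span of $G_1,G_2,\dots$ is dense in $\cC$.
\end{lemma}

\begin{proof}
\emph{Part I. The function $w$ vanishes at no rational $t\in[1,2]$.}
Put $V=(\tX-X)/\rho$, or $V=Xw$ if $\rho=0$. This function has the same zeros as $w$. Fix $t_0\in[0,1]$ and let $W^0(s)=W(t_0+s)-W(t_0)$. By \eqref{eq:voc},
\[
 V(t_0+t)=\frac{\Phi(t_0+t)}{\Phi(t_0)}\int_{[0,t]}\e^{cs-\sigma W^0(s)}\,m_{t_0}(ds),\qquad0\le t\le1.
\]
Here $m_{t_0}$ is the sum of an atom of mass $V(t_0)$ at zero and a measure with a continuous density, and it is independent of $W^0$.

We claim that $V(t_0+1)\ne0$ almost surely on $\{m_{t_0}\ne0\}$. This is clear if the density vanishes. Otherwise, at every path $W^0$, the integral over $[0,1]$ has a nonzero derivative in the direction of some tent function on $[0,1]$. For a given tent function, the zeros with this property are isolated on each line in its direction, so they form a Wiener null set. This proves the claim.

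If $w\not\equiv0$ on $[0,1]$, then $m_0\neq0$, and so $V(1)\ne0$. This forces $m_{t_0}\ne0$ for all $t_0\in[0,1]$. Apply the claim to every rational $t_0$.

\emph{Part II. An annihilating functional.}
Fix a path for which the conclusions of Part I and Lemma~\ref{lem:rough} hold, and for which $g'(\tY(t))\ne0$ for almost every $t\in[0,4]$. Suppose $\ell\in\cC^*$ annihilates every $\zeta_i(4+\cdot)$. It suffices to prove $\ell=0$.

Let $U(t,s)$ be the fundamental solution of \eqref{eq:zeta}. For a forcing $e$ supported in $[0,3]$ and zero history,
\[
 \ell(\zeta(4+\cdot))=\int_0^3p(s)e(s)\,ds,\qquad p(s):=\ell(U(4+\cdot,s)).
\]
The function $p$ is Lipschitz on $[0,3]$, because $s\mapsto U(t,s)$ solves the adjoint equation for $s\le t$. The $h_i$ span a dense subspace of $L^2(1,2)$, so
\[
 p(t)H_1^{[\rho]}(\bY(t),\bw(t))+p(t+1)H_2^{[\rho]}(\bY(t+1),\bw(t+1))=0,\qquad1\le t\le2.
\]
Apply Lemma~\ref{lem:rough} with $\alpha(t)=(p(t),p(t+1),w(t+1),w(t),w(t-1))$. The identity persists when $Y(t+1),Y(t),Y(t-1)$ are replaced by arbitrary $b_1,b_2,b_3$. Only the second term depends on $b_1$. It equals $r\e^{-b_1}p(t+1)\chi_t(b_2)$, where
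\[
 \chi_t(b)=\begin{cases}\rho^{-1}\bigl[\e^{-\rho w(t+1)}g'(b+\rho w(t))-g'(b)\bigr],&\rho>0,\\ w(t)g''(b)-w(t+1)g'(b),&\rho=0.\end{cases}
\]
Hence $p(t+1)\chi_t\equiv0$ for each $t\in[1,2]$.

We next check that $w(t)\ne0$ implies $\chi_t\not\equiv0$. Recall that $g$ is bounded, is not constant, and has a limit at $-\infty$. If $\rho=0$ and $\chi_t\equiv0$, then $g'$ is a multiple of an exponential, which is impossible. If $\rho>0$ and $\chi_t\equiv0$, then $g(b+\beta)=c_1g(b)+c_2$ with $\beta\ne0$ and $c_1>0$. For $c_1\ne1$, iterating in both directions shows that a bounded solution is constant. For $c_1=1$, boundedness gives $c_2=0$, so $g$ is periodic and therefore constant. Both cases are excluded. By Part I and continuity, $p=0$ on $[2,3]$.

\emph{Part III. Conclusion.}
We now know that $\ell$ annihilates $\zeta(4+\cdot)$ for every forcing supported in $[2,3]$. By the choice of this forcing, $\zeta|_{[2,3]}$ can be any $C^1$ function $\psi$ with $\psi(2)=0$. On $[3,4]$ we then have
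\[
 \zeta'-H_1(\btY)\zeta=H_2(\btY)\psi(\cdot-1),\qquad\zeta(3)=\psi(3).
\]
Since $H_2(\btY)\ne0$ almost everywhere, the pairs $(\psi(3),H_2(\btY)\psi(\cdot-1))$ are dense in $\R\times L^1(3,4)$. The resulting segments are therefore dense in $\cC$, and $\ell=0$.
\end{proof}

\subsection{Transversal times}\label{sec:times}
In the rest of this section we assume $\lambda_1>0$ and work under $\PP_N$ with $N<\infty$. Let $\cJ$ be the finite set of gap indices $k$ with $\lambda_k\ge\lambda_{J+1}$, and let $R_j$ satisfy \eqref{eq:R} for all $k\in\cJ$. We suppress the dependence of $E_j$ and $\Pi_j$ on $k$.

At an integer time $a\ge-N$ with $\rho_a>0$, the two solutions define the pair state
\[
 z_a=\bigl(x_a,\rho_a,\rho_a^{-1}\log(\tx_a/x_a)\bigr).
\]
Let $G^a_i$ be the vectors \eqref{eq:G} for this state and the noise on $[a,a+4]$. Let $\mathcal D_a$ be the density of the law of $Y|_{[a,a+4]}$ given $x_a$, relative to the Brownian law in Proposition~\ref{prop:doob}, evaluated at the path.

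\begin{definition}
Let $M\in\mathbb N$. A time $a\ge-N$ with $\rho_a>0$ is \emph{$M$-transversal} if
\begin{itemize}
\item[(i)] $\mathcal D_a\le M$, $\widetilde R_{a+4}\le M$, and $|Y|,|\tY|\le M$ on $[a-1,a+4]$;
\item[(ii)] for every $k\in\cJ$ there is a set $I\subset\{1,\dots,M\}$ of size $k$ such that the map $G_I=(G_i^a)_{i\in I}:\R^k\to\cC$ satisfies $\|G_I\|\le M$ and $\det(\widetilde\Pi_{a+4}G_I)\ge1/M$.
\end{itemize}
\end{definition}

Given compact sets $\cK\subset\cC_+$, $\cK'\subset\cC$ and a constant $R_*$, call $a$ \emph{regular} for the path $X$ if $x_{a-1},\dots,x_{a+4}\in\cK$, if $\mathcal D_a,R_{a+4}\le R_*$, and if the unit sphere of $E_{a+4}$ lies in $\cK'$ for each $k\in\cJ$. We fix $\cK,\cK',R_*$ so that a given time is regular with probability at least $19/20$. This is possible by tightness, applied also in the Polish space of nonempty compact subsets of $\cC$. Call $a>-N$ \emph{admissible} if it is regular for both $X$ and $\tX$ and
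\begin{equation}\label{eq:admissible}
 d_{j+1}\ge\e^{-10(L+3)}d_j>0\qquad\text{for }j=a-1\text{ and }j=a.
\end{equation}

\begin{lemma}\label{lem:many}
For every $p>0$ there is $M$ with the following property. For any $N$ and any $q$ consecutive integers larger than $-N$, the $\PP_N$-probability that at least $q/2$ of them are admissible and none is $M$-transversal is at most $p^q$.
\end{lemma}

\begin{proof}
On $\cK$ the distances $d_j$ and $\rho_j$ are comparable. At an admissible time we therefore have $\rho_a\ge c_*\rho_{a-1}$ and $\rho_{a+1}\ge c_*\rho_a$ for a fixed $c_*>0$. On $[a-1,a]$,
\[
 |(\tY-Y)'|\le C(\rho_{a-1}+\rho_a)\le C'\rho_a.
\]
By the Arzel\`a--Ascoli theorem, $z_a$ lies in a fixed compact set $\mathcal Z$ of pair states.

Say that $(z,W)$ is \emph{$m$-spanning} if every point of $\cK'$ is at distance less than $1/(2R_*)$ from $\{\sum_{i\le m}\xi_iG_i:|\xi_i|\le m\}$. This is an open condition. Let $\mathcal B_m$ be the set of $(z,W)$ that are not $m$-spanning and satisfy $\sup_{[0,1]}|w|\ge c_*$. These sets are closed and decrease with $m$. The functions $z\mapsto\PP\{(z,W)\in\mathcal B_m\}$ are thus upper semicontinuous, and by Lemma~\ref{lem:dense} they decrease to zero. By Dini's theorem, their supremum $p_m$ over $\mathcal Z$ tends to zero. Choose $m$ with $2p_m^{1/8}\le p$.

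Suppose $a$ is admissible and $z_a$, with the noise after $a$, is $m$-spanning. Since $\|\widetilde\Pi_{a+4}\|\le R_*$, each unit vector of $\widetilde E_{a+4}$ is within $1/2$ of some $\sum_{i\le m}\xi_i\widetilde\Pi_{a+4}G_i^a$ with $|\xi_i|\le m$. By iteration, the unit ball consists of such sums with $|\xi_i|\le2m$. By the Cauchy--Binet formula, some $k$ of the vectors $\widetilde\Pi_{a+4}G_i^a$ have a determinant bounded below by a positive constant depending on $m$. Gronwall's inequality bounds $\|G_i^a\|$ for $i\le m$. So $a$ is $M$-transversal for a constant $M=M(m)$.

On the event in the statement, at least $q/2$ of the events
\[
 \{z_a\in\mathcal Z,\ (z_a,W(a+\cdot)-W(a))\in\mathcal B_m\}
\]
therefore occur, and at least $q/8$ of these have indices in one residue class modulo $4$. Each event is decided by time $a+4$ and has conditional probability at most $p_m$ given both paths up to time $a$. A union bound over subsets gives $2^qp_m^{q/8}\le p^q$.
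\end{proof}

\subsection{Volume growth near a typical orbit}\label{sec:cones}
A measurable set $\cG$ of paths is \emph{uniform} if the splittings and norms of Section~\ref{sec:solutions} exist on it and there is a deterministic nondecreasing function $\omega(m)=o(m)$ that bounds each of
\begin{gather*}
 \log R_{-m},\qquad\Bigl|\sum_{j=-m}^{-1}\log\Lambda_j-mL\Bigr|,\qquad\bigl|\log\det(A_{-m,0}|_{E_{-m}})-m\Sigma_k\bigr|,\\
 \bigl|\#\{-m\le a<0:a\text{ is regular}\}-m\,\PP\{0\text{ is regular}\}\bigr|
\end{gather*}
on $\cG$, for all $m\ge0$ and $k\in\cJ$. By the ergodic theorem and Egorov's theorem, there are uniform sets of probability arbitrarily close to one.

Fix a uniform set $\cG$ and $\eps\in(0,1/4)$. Choose $0<\eta\le\eps/8$ with $\eta<\lambda^+-\lambda^-$ for every $k\in\cJ$. For $u>0$ and $j\le0$, put $s_j=u+|j|$ and
\[
 K_j=\{v\in\cC:|(I-\Pi_j)v|_j\le\e^{\eta s_j}|\Pi_jv|_j\}.
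\]

\begin{lemma}\label{lem:cone}
There is $u_0=u_0(\eps,\cG)$ such that the following holds for $u\ge u_0$, $k\in\cJ$, $m\ge0$, and every path in $\cG$. Let $B_j$ be operators with $\|B_j-A_j\|\le2\Lambda_j\e^{-\eps s_j}$ for $-m\le j<0$, and let $V:\R^k\to\cC$ be linear and injective with range in $K_{-m}$. Then
\[
 \det(\Pi_0B_{-1}\cdots B_{-m}V)\ge\tfrac12\,\e^{m\Sigma_k-\omega(m)}\det(\Pi_{-m}V).
\]
\end{lemma}

\begin{proof}
For large $u$ we have $R_{j+1},\Lambda_j\le\e^{\eta s_j}$ for all $j<0$. If $v\in K_j$, then $\|v\|\le2\e^{\eta s_j}|\Pi_jv|_j$. By \eqref{eq:R}, both components of $(B_j-A_j)v$ have adapted norm at most $\delta_j|\Pi_jv|_j$, where $\delta_j=4\e^{-\eps s_j/2}$. Thus \eqref{eq:adapted} gives
\begin{align*}
 |\Pi_{j+1}B_jv|_{j+1}&\ge(\e^{\lambda^+}-\delta_j)|\Pi_jv|_j,\\
 |(I-\Pi_{j+1})B_jv|_{j+1}&\le(\e^{\lambda^-}+\delta_j)\e^{\eta s_j}|\Pi_jv|_j.
\end{align*}
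For large $u$, it follows that $B_j$ maps $K_j\setminus\{0\}$ into $K_{j+1}\setminus\{0\}$. On a $k$-dimensional subspace of $K_j$ we can write $\Pi_{j+1}B_j=(I+Q_j)A_j\Pi_j$, where $Q_j$ acts on $E_{j+1}$ with adapted norm at most $\delta_j\e^{-\lambda^+}$. Hence $\det(I+Q_j)\ge(1-\delta_j\e^{-\lambda^+})^k$. The product of these numbers over all $j<0$ tends to one as $u\to\infty$.
\end{proof}

\subsection{The probability of an encounter}\label{sec:encounter}
For $u>0$ and an integer $n\ge0$, we write from now on
\[
 s=u+n,\qquad q=\lceil\eps s\rceil.
\]
If $s$ is large, depending on $\eps$ and $\cG$, then on $\cG$
\begin{equation}\label{eq:window}
 \sum_{j=-n-q}^{-n-1}\log\Lambda_j\le(L+1)q.
\end{equation}

\begin{lemma}[Encounter estimate]\label{lem:key}
Let $a$ be an integer with $-n-q\le a\le-n$ and $-N\le a\le-4$. Let $\mathcal E$ be the event that $\tX\in\cG$, that $a$ is $M$-transversal, and that
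\[
 \rho_a\ge\e^{-(L+3)q},\qquad d_j<\e^{-\eps s_j}\quad(-n<j\le0),\qquad d_0<\e^{-u}.
\]
If $u\ge u_0(\eps,\cG)$ and $s\ge s_*(\eps,\cG,M)$, then
\[
 \PP_N(\mathcal E)\le\exp(-ku-n\Sigma_k+C_*\eps s)\qquad\text{for all }k\in\cJ,
\]
where $C_*$ depends only on the equation.
\end{lemma}

\begin{proof}
We write $C_M$ for constants depending on $M$ and the equation. Fix $k$. At the cost of a factor $M^k$, we may also fix the set $I$ in the definition of transversality.

\emph{Part I. Reduction to a volume.}
The pair $(X,\tX)$ is a function of $Y$ and of the independent path $\tX|_{(-\infty,-N]}$. Define a measure $\mathbb Q$ like $\PP_N$, except that on $[a,a+4]$ the process $Y$ moves as $\sigma$ times an independent Brownian motion. After time $a+4$ it continues from $x_{a+4}$ according to the equation. Then $\PP_N=\mathcal D_a\mathbb Q$, so $\PP_N(\mathcal E)\le M\mathbb Q(\mathcal E)$.

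Let $\xi\in\R^k$ consist of the Faber--Schauder coefficients of $Y$ on $[a+1,a+2]$ with indices in $I$. Under $\mathbb Q$, this vector is standard normal and independent of all remaining data: the other coefficients, $Y$ outside $(a+1,a+2)$, and $\tX|_{(-\infty,-N]}$. Freeze these data, and let $S\subset\R^k$ be the set of $\xi$ for which $\mathcal E$ occurs. It suffices to bound the Lebesgue measure of $S$.

The number $\rho_a$ does not depend on $\xi$. Neither do $x_j$ and $\varphi_j$ for $j\ge a+4$. Since $|Y|\le M$ on $[a+1,a+2]$, the set $S$ lies in a ball of radius $C_M$. We cover it by at most $C_M\delta^{-k}$ balls with centers in $S$ and radius $\delta=\e^{-(L+5)q}$. Let $U$ be one of them, with center $\xi^*$. Below, the operators $A_j$, projections, norms and cones are those of the path $\tX(\xi^*)\in\cG$. Put $m=-a-4$.

\emph{Part II. The initial derivative.}
By \eqref{eq:log} and Lemma~\ref{lem:map}, the second derivative of $\xi\mapsto\tx_{-m}(\xi)$ is at most $C_M$ on $U$. Together with \eqref{eq:G}, this gives
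\[
 \|\rho_a^{-1}D\tx_{-m}(\xi)-G_I(\xi^*)\|\le C_M\delta/\rho_a\le C_M\e^{-2q},\qquad\xi\in U.
\]
Let $V$ be any average of $D\tx_{-m}$ over a segment in $U$, possibly a single point. By transversality, for large $s$ we have $\det(\Pi_{-m}V)\ge\rho_a^k/(2M)$, and $|(I-\Pi_{-m})v|_{-m}\le C_M|\Pi_{-m}v|_{-m}$ on the range of $V$. As $s_{-m}\ge s-4$, this range lies in $K_{-m}$ for large $s$.

\emph{Part III. The orbits stay close.}
We claim that
\begin{equation}\label{eq:shadow}
 \|\tx_j(\xi)-\tx_j(\xi^*)\|\le2\e^{-\eps s_j},\qquad\xi\in S\cap U,\quad-m\le j\le0.
\end{equation}
For $j>-n$, both points are within $\e^{-\eps s_j}$ of $x_j$. For $j\le-n$, \eqref{eq:window} bounds the left side by $C_M\delta\e^{(L+1)q}\le\e^{-2q}$, and $\eps s_j\le\eps(s+q)\le2q$.

\emph{Part IV. Change of variables.}
Define $\Theta:U\to E_0$ by $\Theta(\xi)=\Pi_0\tx_0(\xi)$. For $\xi,\xi'\in S\cap U$,
\[
 \Theta(\xi)-\Theta(\xi')=\Pi_0B_{-1}\cdots B_{-m}V(\xi-\xi'),
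\]
where $V$ is as in Part II and $B_j$ is the average of $D\varphi_j$ over the segment from $\tx_j(\xi')$ to $\tx_j(\xi)$. For $\xi=\xi'$ the same product is $D\Theta(\xi)$. By \eqref{eq:shadow} and Lemma~\ref{lem:map}, Lemma~\ref{lem:cone} applies. Hence $\Theta$ is injective on $S\cap U$, and its Jacobian there is at least $\rho_a^k\e^{m\Sigma_k-\omega(m)}/(4M)$.

The image of $S\cap U$ lies in the ball of radius $\e^{\omega(0)-u}$ about $\Pi_0x_0$. The area formula, summed over the balls $U$, yields
\[
 \operatorname{Leb}(S)\le C_M(\delta\rho_a)^{-k}\exp\bigl(-ku-m\Sigma_k+(k+1)\omega(m)\bigr).
\]
Finally, $(\delta\rho_a)^{-1}\le\e^{(2L+8)q}$, $|m-n|\le q+4$, and $\omega(m)=o(s)$.
\end{proof}

\section{Main results}\label{sec:proofs}
\noindent Let $\PP_W$ be the conditional law of the whole path given $W$. For $u>0$ and integers $l\ge0$, define the random variable
\[
 \pi(u,l)=\PP_W\{\tX:d_j<\e^{-u}\text{ for all }-l\le j\le0\}.
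\]
In particular, $\pi(u,0)=\mu_W(B(x_0,\e^{-u}))$. We bound $\pi$ from both sides.

When $\lambda_1>0$, put $\Gamma(u,n)=\max_{k\in\cJ}(ku+n\Sigma_k)$. There are constants $c_1,C_1>0$ such that
\begin{equation}\label{eq:Gamma}
 c_1s\le\Gamma(u,n)\le C_1s,\qquad\Gamma(u,n)\ge n\sum_i\max\{\lambda_i,0\},\qquad\Gamma(u,n)\ge\Dky\,u.
\end{equation}
For the first two lower bounds, take for $k$ the number of positive exponents. For the last, take $k=J$ if $\lambda_{J+1}=-\infty$. Otherwise let $k\le J<k'$ be the consecutive gap indices with $\lambda_{k+1}=\dots=\lambda_{k'}=\lambda_{J+1}$. Both belong to $\cJ$, and $(\Dky,0)$ is a convex combination of $(k,\Sigma_k)$ and $(k',\Sigma_{k'})$.

\begin{proposition}\label{prop:small}
Suppose $\lambda_1>0$. Let $\cG$ be uniform, and let $\eps\in(0,1/4)$ satisfy $c_1\sqrt\eps\ge(C_*+2)\eps$. For all large $u$ and all $l\ge0$ with $\eps(u+l)\le u$,
\[
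 \PP_\infty\bigl\{X,\tX\in\cG,\ d_j<\e^{-u}\text{ for }-l\le j\le0\bigr\}\le\exp\Bigl(-(1-\sqrt\eps)\min_{n\ge l}\Gamma(u,n)\Bigr).
\]
\end{proposition}

\begin{proof}
Call the event $\mathcal A$. It is the intersection of $\cG\times\cG$ with an open set, hence a countable disjoint union of measurable rectangles. By \eqref{eq:rect} and Fatou's lemma, $\PP_\infty(\mathcal A)\le\liminf_N\PP_N(\mathcal A)$. We therefore fix $u,l$ and let $N\to\infty$.

On $\mathcal A$, let $n$ be the smallest integer in $[0,N]$ with
\[
 d_{-n}\ge\e^{-\eps(u+n)}.
\]
Then $n>l$. The probability that no such $n$ exists tends to zero, because $x_{-N}$ and $\tx_{-N}$ are independent with the non-atomic law $\nu$. By the choice of $\eps$, the bound of Lemma~\ref{lem:key}, with the best $k$, is at most
\begin{equation}\label{eq:term}
 \beta_n:=\exp\bigl(-(1-\sqrt\eps)\Gamma(u,n)-2\eps s\bigr).
\end{equation}

\emph{Part I. The case $n+q\le N$.}
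By \eqref{eq:window} and $d_{j+1}\le\Lambda_jd_j$,
\begin{equation}\label{eq:far}
 d_j\ge\e^{-(L+2)q},\qquad-n-q\le j\le-n.
\end{equation}
The numbers $\theta_j=\log(\Lambda_jd_j/d_{j+1})$ are nonnegative. Since $d_{-n-q}\le2\e^{\omega(n+q)}$, for large $u$ we have
\[
 \sum_{j=-n-q}^{-n-1}\theta_j\le(L+1)q+\log d_{-n-q}-\log d_{-n}\le(L+3)q.
\]
At most $q/10$ of these terms exceed $10(L+3)$. Consider the $q-4$ times $a$ with $-n-q<a\le-n-4$. At most $q/5$ of them violate \eqref{eq:admissible}, and at most $q/10+4\omega(n+q)$ fail to be regular for $X$ or for $\tX$. For large $u$, at least half of them are therefore admissible.

Choose $p$ so small that $p^{\eps/2}\le\e^{-C_1}$, and take $M$ from Lemma~\ref{lem:many}. Outside an event of probability $p^{q-4}\le\e^{-C_1s}\le\beta_n$, one of these times $a$ is $M$-transversal. At that time $\rho_a\ge\e^{-M}d_a$, so \eqref{eq:far} gives $\rho_a\ge\e^{-(L+3)q}$ for large $u$. By the minimality of $n$, the event $\mathcal E$ of Lemma~\ref{lem:key} occurs. Summing over $a$ and $n$, the present case has probability at most
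\[
 \sum_{n>l}(q+1)\beta_n\le\exp\Bigl(-(1-\sqrt\eps)\min_{n\ge l}\Gamma(u,n)\Bigr).
\]
The lower bound required of $u$ does not depend on $N$ or $l$.

\emph{Part II. The case $n+q>N$.}
Here $n\ge N/2$ for large $N$, and we vary the noise at $a=-N$. The law of the two paths seen from time $-N$ does not depend on $N$, and $X(-N)\ne\tX(-N)$ almost surely. Let $p'>0$. By Lemma~\ref{lem:dense}, there is $M'$ independent of $N$ such that, with probability at least $1-p'$, the time $-N$ is $M'$-transversal and $\rho_{-N}\ge1/M'$.

For large $N$, we have $s\ge s_*(\eps,\cG,M')$ and $1/M'\ge\e^{-(L+3)q}$. Lemma~\ref{lem:key} then bounds the probability of this case by $p'+\sum_{n\ge N/2}\beta_n$. Let $N\to\infty$ and then $p'\to0$.
\end{proof}

The opposite bound requires no condition on $\lambda_1$.

\begin{proposition}\label{prop:large}
Let $\kappa>0$ and $S_\kappa=\sum_i\max\{\lambda_i+\kappa,0\}$. Almost surely,
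\[
 \limsup_{u+l\to\infty}\frac{-\log\pi(u,l)}{l+u/\kappa}\le S_\kappa.
\]
\end{proposition}

\begin{proof}
Let $N_m$ be the least number of open balls of radius $\e^{-\kappa m}/4$ that cover the closure of the image of the unit ball under $A_{0,m}$. Decompose $\cC$ into the finitely many Oseledets spaces with exponent at least $-\kappa$ and their invariant complement. Covering each component separately gives $\limsup m^{-1}\log N_m\le S_\kappa$ almost surely.

Put $N_m'=\exp(C\e^\kappa\sum_{j=0}^{m-1}\Lambda_j^2)$, with $C$ from Lemma~\ref{lem:map}. The variables $m^{-1}\log N_m'$ are uniformly integrable. Given $\eps>0$, we can thus fix $m$ with
\[
 \EE\log\min\{N_m,N_m'\}<m(S_\kappa+\eps).
\]
For $\delta_0\in(0,1)$, let $\cN=\min\{N_m,N_m'\}$ if $\delta_0\sup\|D^2\varphi_{0,m}\|\le\e^{-\kappa m}/2$, and $\cN=N_m'$ otherwise. This is a function of $x_0$ and $W$. By dominated convergence, $\EE\log\cN<m(S_\kappa+\eps)$ for some small $\delta_0$. By Taylor's formula and Lemma~\ref{lem:map}, every set of diameter at most $\delta\le\delta_0$ that contains $x_0$ has an image under $\varphi_{0,m}$ that is covered by at most $\cN$ sets of diameter at most $\delta\e^{-\kappa m}$.

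Fix a Borel set $Q\subset\cC_+$ with diameter at most $\delta_0$ and $\nu(Q)>0$. For fixed $W$ and $i\ge1$, regard $Q$ as a set of states at time $-im$ and subdivide it $i$ times, as follows. A cell of generation $i'<i$ has an image at time $(i'-i)m$ of diameter at most $\delta_0\e^{-\kappa mi'}$. Split it into Borel cells with the corresponding property for $i'+1$, their number being at most the infimum of $\cN$ over that image, with the noise shifted accordingly. Give $Q$ weight one, and divide the weight of each cell equally among its parts.

The final weights sum to one. If $x_{-im}\in Q$, its final cell has weight at least $\prod_{i'=1}^i(\cN\circ T^{-i'm})^{-1}$. Measure cells by the law of $x_{-im}$ given $W$. The cells whose mass is less than $i^{-2}$ times their weight have total mass at most $i^{-2}$. By the Borel--Cantelli lemma and the ergodic theorem, almost surely, for all large $i$ with $x_{-im}\in Q$,
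\[
 \PP_W\bigl\{\tX:d_j\le\e^{-\kappa(j+im)}\text{ for }j=-im,\dots,-m,0\bigr\}\ge\e^{-im(S_\kappa+\eps)}.
\]
Since $\Lambda_j$ is tempered, these paths satisfy $d_j\le\e^{-\kappa(j+im)+o(i)}$ at every integer $j\in[-im,0]$.

Given $u$ and $l$, take the least $i$ with $x_{-im}\in Q$ and $im\ge(1+\eps)(l+u/\kappa)$. By the ergodic theorem, the two sides of this inequality are asymptotically equal. For large $u+l$, the paths above have $d_j<\e^{-u}$ for $-l\le j\le0$. The upper limit in the statement is therefore at most $(1+\eps)(S_\kappa+\eps)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:KY} and~\ref{thm:pesin}]
\emph{Part I. Upper bounds.}
Proposition~\ref{prop:large} with $l=0$ bounds the upper limit in \eqref{eq:exact} by $S_\kappa/\kappa$. This equals $\Dky$ for $\kappa=|\lambda_{J+1}|$. If $\lambda_{J+1}=-\infty$, it tends to $\Dky$ as $\kappa\to\infty$. Taking $u=\delta t$ and $l=\lceil t\rceil$ gives $\overline h(\delta)\le(1+\delta/\kappa)S_\kappa$. We let $\delta\to0$ and then $\kappa\to0$ along a sequence. This proves Theorem~\ref{thm:KY} when $\lambda_1<0$ and Theorem~\ref{thm:pesin} when $\lambda_1\le0$, since the asserted limits are then zero.

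\emph{Part II. Lower bounds.}
Suppose $\lambda_1>0$, and take $\cG$ and $\eps$ as in Proposition~\ref{prop:small}. Define $\pi^\cG(u,l)$ like $\pi(u,l)$, with the further requirement $\tX\in\cG$. That proposition bounds $\EE[\mathbf 1_\cG\,\pi^\cG(u,l)]$.

To remove the restriction, write $\mathsf B(X,\delta)$ for balls in the pseudometric $\max_{-l\le j\le0}d_j$. If $X\in\mathsf B(X',\e^{-u-1})$, then $\mathsf B(X',\e^{-u-1})\subset\mathsf B(X,\e^{-u})$. Fubini's theorem gives
\[
 \int_\cG\frac{\pi(u+1,l)}{\pi^\cG(u,l)}\,d\PP_W
 =\int\!\!\int_{\cG\cap\mathsf B(X',\e^{-u-1})}\frac{\PP_W(dX)}{\PP_W(\cG\cap\mathsf B(X,\e^{-u}))}\,\PP_W(dX')\le1.
\]
Consider either the sequence $(u,l)=(i,0)$, or the sequence $(u,l)=(\delta i-1,i)$ with $\eps<\delta/(1+\delta)$, where $i\to\infty$ through the integers. Apply Markov's inequality and the Borel--Cantelli lemma to both expectations. Almost surely on $\cG$, for large $i$,
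\[
 \pi(u+1,l)\le i^4\exp\Bigl(-(1-\sqrt\eps)\min_{n\ge l}\Gamma(u,n)\Bigr).
\]
By \eqref{eq:Gamma} and the monotonicity of $\pi$, the first sequence shows that the lower limit in \eqref{eq:exact}, at $x=x_0$, is at least $(1-\sqrt\eps)\Dky$. The second shows that $\underline h(\delta)\ge(1-\sqrt\eps)\sum_i\max\{\lambda_i,0\}$. Now let $\PP(\cG)\to1$ and $\eps\to0$. As $\underline h$ is monotone, it suffices to consider rational $\delta$. Since $x_0$ has conditional law $\mu_W$, both theorems follow.
\end{proof}

\section{Interpretation of the main results}\label{sec:interp}
\subsection{Conditioning on the noise}
The histograms and phase portraits in \cite{BS} display projections of $\nu=\EE\mu_W$. By the proof of Proposition~\ref{prop:doob}, in logarithmic coordinates $\nu$ is equivalent to the law of a Brownian path with a randomized starting point. It is therefore infinite dimensional for all parameters, whether or not the dynamics is chaotic. The finite dimensional object that corresponds to the attractor of \eqref{eq:det} appears once the noise is fixed. Theorem~\ref{thm:KY} shows that its dimension can be read off from the linearization along a single solution.

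\subsection{What remains open}
The exponent $\lambda_1$ is not the exponent at zero that governs persistence in \cite{BS}. Computations for \eqref{eq:det} suggest that $\lambda_1>0$ at the classical chaotic parameters when $\sigma$ is small, but we do not prove this. If $\lambda_1=0$, we obtain only the upper bound in \eqref{eq:exact}. We have not identified the local entropy of Theorem~\ref{thm:pesin} with the Kolmogorov--Sinai entropy relative to the noise; for diffeomorphisms of compact manifolds the corresponding identification is made in \cite{BRH}. Lastly, our estimates are not uniform as $\sigma\to0$, so the Kaplan--Yorke conjecture for the deterministic equation \eqref{eq:det} remains open.

\end{document}
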